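\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}

\title{Sharp criteria for infinitely many cut times,\\ and a proof of the Diaconis--Freedman conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a pathwise criterion for a Markov chain to have infinitely many cut times. It contains the Green's function criterion of Halberstam and Hutchcroft (Ann.\ Probab.\ 2023), requires no rate of decay in time, and is necessary as well as sufficient for birth-death chains with outward drift. The method also shows that the random walk on any network has infinitely many cut times if its displacement is eventually at least $\sqrt n\exp[-C(\log\log n)^2]$, and the exponent $2$ is optimal. By a separate argument, we prove the conjecture of Diaconis and Freedman (Ann.\ Probab.\ 1980) for every transient Markov chain, and we show that its analogue for occupation numbers is false.
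\end{abstract}

\section{Introduction}

A sequence $(x_n)_{n\geq0}$ has a \textbf{cut time} at $n$ if none of $x_0,\dots,x_n$ occurs again after time $n$. Simple random walk on $\Z^d$, $d\geq3$, has infinitely many cut times almost surely \cite{ET,Law,JP}, as does simple random walk on any transient Cayley graph \cite{JP,Bla}. Transience alone is not enough. James, Lyons and Peres \cite{JLP} found a transient birth-death chain with finitely many cut times, and Cs\'aki, F\"oldes and R\'ev\'esz \cite{CFR} located the threshold for birth-death chains with outward drift under a technical assumption. Benjamini, Gurel-Gurevich and Schramm \cite{BGS} gave a counterexample of bounded degree, and showed that the expected number of cut times is nevertheless infinite for every transient chain.

The most general sufficient condition known to us is due to Halberstam and Hutchcroft \cite{HH}. Let $X$ be a trajectory of a Markov chain with countable state space $\Omega$, transition kernel $P$ and Green's function $\bbG=\sum_{n\geq0}P^n$. They proved that $X$ has infinitely many cut times almost surely if there is a deterministic decreasing bijection $\Phi:[0,\infty)\to(0,1]$ with
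\begin{equation}\label{eq:HH}
\int_0^1\frac{\mathrm du}{u(1\vee\log\Phi^{-1}(u))}=\infty
\qquad\text{and}\qquad \bbG(X_n,X_m)=O(\Phi(n))\quad\text{a.s.\ for each }m.
\end{equation}
They applied this to superdiffusive walks and to the Diaconis--Freedman conjecture. In this paper we strengthen their theorem, find the optimal exponent in the first application, and remove the extra hypothesis from the second.

Our main theorem concerns an arbitrary \textbf{superharmonic} function, meaning a function $h:\Omega\to[0,\infty)$ with $Ph\leq h$. The basic example is $\bbG(\cdot,y)$ for a transient state $y$. Write $Z_n=h(X_n)$ and $Z_n^*=\min_{m\leq n}Z_m$. The \textbf{records} $z_0>z_1>\cdots$ are the distinct values taken by $Z^*$.

\begin{theorem}\label{thm:main}
Let $X$ be a trajectory of a countable Markov chain and let $h$ be superharmonic. Then $X$ has infinitely many cut times almost surely on the event that there are infinitely many records and
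\begin{equation}\label{eq:main}
\sum_{k=1}^\infty\frac{\log(z_{k-1}/z_k)}{\log(k+1)}=\infty.
\end{equation}
\end{theorem}

\begin{remark}
For birth-death chains with outward drift and $h=\bbG(\cdot,0)$, condition \eqref{eq:main} is also necessary; see Section~\ref{sec:sharp}. We do not claim that it is necessary for general chains.
\end{remark}

The next corollary expresses the criterion in terms of time and of the range $R_n=|\{X_0,\dots,X_n\}|$.

\begin{corollary}\label{cor:time}
In the same setting, $X$ has infinitely many cut times almost surely on the event that $0<Z_n^*\to0$ and at least one of the following holds:
\[
\text{\emph{(a)}}\ \ \sum_{n\geq2}\frac{\log(1/Z_n^*)}{n(\log n)^2}=\infty;
\qquad\qquad
\text{\emph{(b)}}\ \ Z_n\leq R_n^{-c}\text{ infinitely often, for some }c>0.
\]
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:time} given Theorem \ref{thm:main}]
Suppose that the series \eqref{eq:main} converges. By Tonelli's theorem it equals
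\[
\sum_{n\geq1}\Bigl(\frac1{\log(n+1)}-\frac1{\log(n+2)}\Bigr)\log\frac{z_0}{z_n}.
\]
Since $Z_n^*\geq z_n$, (a) fails. Kronecker's lemma gives $\log(z_0/z_k)=o(\log k)$. Since $Z_n\geq z_{R_n}$ and $R_n\to\infty$, (b) fails too.
\end{proof}

Part (a) contains the theorem of \cite{HH}. Indeed, the integral in \eqref{eq:HH} equals $\int_e^\infty \log(1/\Phi(t))\,t^{-1}(\log t)^{-2}\,\mathrm dt$ by Tonelli's theorem. Each change of communicating class gives a cut time, and if $X$ ends in a single class then \eqref{eq:HH} implies (a) for $h=\bbG(\cdot,y)$, where $y$ is any visited state of that class.

The improvement is strict. For example, attach finitely many leaves to each vertex of $\Z^3$. This does not affect the law of the series \eqref{eq:main} for $h=\bbG(\cdot,0)$, but it destroys \eqref{eq:HH} if the number of leaves grows quickly enough. Note also that the times in (b) may be random and arbitrarily sparse.

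\medskip
\textbf{Nearly diffusive walks have infinitely many cut times.}
The estimate behind Theorem~\ref{thm:main} also applies when nothing is known about the Green's function. It shows that approximate cut times force exact ones. We write $X[a,b]=\{X_n:a\leq n\leq b\}$, and similarly for half-open intervals.

\begin{theorem}\label{thm:approx}
Let $X$ be a trajectory of a countable Markov chain. Let $(n_k)_{k\geq1}$ be deterministic positive integers with $n_{k+1}\geq2n_k$ and $\sum_{k\geq2}\log k/\log n_k=\infty$. Then $X$ has infinitely many cut times almost surely on the event that $X[0,n_k]\cap X[n_{k+1},\infty)=\emptyset$ for all large $k$. In particular, the same conclusion holds on the event that, for some $C<\infty$,
\begin{equation}\label{eq:approx}
X[0,n]\cap X\bigl[ne^{C(\log\log n)^2},\infty\bigr)=\emptyset\qquad\text{for all large }n.
\end{equation}
\end{theorem}

By a \textbf{network} we mean a countable connected graph with positive conductances such that the total conductance $c(v)$ at each vertex is finite. We write $d$ for the graph distance.

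\begin{theorem}\label{thm:speed}
The random walk on any network has infinitely many cut times almost surely on the event that, for some $C<\infty$,
\begin{equation}\label{eq:speed}
d(X_0,X_n)\geq\sqrt n\,e^{-C(\log\log n)^2}\qquad\text{for all large }n.
\end{equation}
\end{theorem}

The corresponding theorem of \cite{HH} requires displacement at least of order $\sqrt n(\log n)^r$ with $r>3/2$, as well as local finiteness and $\inf_vc(v)>0$. Theorem~\ref{thm:speed} shows that the true threshold lies below the diffusive scale. The exponent $2$ cannot be increased in either \eqref{eq:approx} or \eqref{eq:speed} (Proposition~\ref{prop:sharp}).

\medskip
\textbf{The Diaconis--Freedman conjecture.}
Let $N_n(x,y)$ be the number of steps from $x$ to $y$ among the first $n$ steps of $X$. The limits $N(x,y)$ are the \textbf{crossing numbers}, and
\[
\mathcal E=\bigcap_{n}\sigma(N_n,X_n,X_{n+1},\dots)
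\]
is the \textbf{partially exchangeable $\sigma$-algebra}. Diaconis and Freedman \cite{DF} conjectured that $N$ generates $\mathcal E$ for every transient chain; see also \cite[Conjecture 1.1]{JLP}. James and Peres \cite{JP} proved this when there are infinitely many cut times, which is how \cite{HH} obtains it under \eqref{eq:HH}. It is also known for nearest-neighbour walks on trees \cite{JLP}. No criterion for cut times can cover all transient chains, so we argue differently.

\begin{theorem}\label{thm:DF}
Let $X$ be a trajectory of a countable Markov chain that almost surely visits each state finitely often. Then $\mathcal E=\sigma(N)$ up to null sets.
\end{theorem}

The proof applies to every transient partially exchangeable sequence, and it describes the conditional law of $X$ given $N$ by a rule that does not involve $P$. Kaimanovich asked when the analogous statement holds for the numbers of visits to states (see \cite{JLP}). Proposition~\ref{prop:Kai} shows that it can fail.

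\medskip
\noindent\textbf{Organisation.} Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:approx} and~\ref{thm:speed} in Section~\ref{sec:speed}. Section~\ref{sec:DF}, which can be read on its own, proves Theorem~\ref{thm:DF}. Section~\ref{sec:sharp} treats sharpness.

\medskip
\noindent\textbf{Notation.} We put $\N=\{1,2,\dots\}$ and $\cF_n=\sigma(X_0,\dots,X_n)$. For $t\in\N\cup\{\infty\}$, we write $\bbH_t(x,A)$ for the probability that the chain started at $x$ is in $A$ at some time $0\leq n<t$.

\section{Proof of the main theorem}\label{sec:main}

\subsection{The strategy and a martingale estimate}

The idea of finding cut times among the records of a supermartingale comes from \cite{BGS,HH}. In \cite{HH} these are counted on each exponential scale of the Green's function. We instead let the chain make successive attempts to escape from its past, starting each attempt only after the previous one has failed. If all attempts fail then their initial chances of success are summable, and Doob's inequality limits how large these chances can become while the attempts are under way.

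We use L\'evy's \textbf{conditional Borel--Cantelli lemma}: if $(\mathcal G_i)$ is a filtration and the variables $\zeta_i\geq0$ are uniformly bounded and $\mathcal G_{i+1}$-measurable, then almost surely $\sum\zeta_i$ and $\sum\bbE[\zeta_i\mid\mathcal G_i]$ converge or diverge together. This holds because a martingale with bounded increments either converges or is unbounded in both directions \cite[Section 4.3]{Dur}.

\begin{lemma}\label{lem:mart}
Let $\sigma_1\leq\sigma_2\leq\cdots\leq\infty$ be stopping times, let $F_i\in\cF_{\sigma_{i+1}}$, and let $s_i=\sup_{n\geq0}\bbP(F_i\mid\cF_{\sigma_i+n})$. Almost surely on the event that only finitely many $F_i$ occur,
\[
s_i\to0\qquad\text{and}\qquad\sum_{i\geq1}\frac{s_i}{\log(i+1)}<\infty.
\]
\end{lemma}

\begin{proof}
Let $q_i=\bbP(F_i\mid\cF_{\sigma_i})$. By conditional Borel--Cantelli, $\sum q_i<\infty$ almost surely on the event in question. Doob's maximal inequality gives $\bbP(s_i>t\mid\cF_{\sigma_i})\leq q_i/t$, and so
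\[
\bbE[s_i\mid\cF_{\sigma_i}]\leq\frac1{(i+1)^2}+\int_{(i+1)^{-2}}^1\frac{q_i}t\,\mathrm dt=\frac1{(i+1)^2}+2q_i\log(i+1).
\]
The martingale $\bbP(F_i\mid\cF_n)$ is constant from time $\sigma_{i+1}$ onwards, so $s_i$ is $\cF_{\sigma_{i+1}}$-measurable. Now apply conditional Borel--Cantelli to $s_i/\log(i+1)$, and to $\mathbf 1(s_i>t)$ for each rational $t>0$.
\end{proof}

\subsection{The structure of a trajectory with finitely many cut times}

For $m\geq1$, let
\[
\rho(m)=\inf\{n\geq m:X_n\in X[0,m)\}.
\]
Thus $m-1$ is a cut time exactly when $\rho(m)=\infty$. The next proposition allows each attempt a deadline $T$, which will be needed in Section~\ref{sec:speed}.

\begin{proposition}\label{prop:ladder}
Let $T:\N\to\N\cup\{\infty\}$ be deterministic and let $S\subseteq\N$ be a random set with $\{n\in S\}\in\cF_n$ for each $n$. Almost surely on the event that $S$ is infinite and $\rho(m)<T(m)$ for all large $m$, there are times $\sigma_1<\sigma_2<\cdots$ in $S$ and numbers $\eps_i\in[0,\infty)$ such that the following hold, where $A_i=X[0,\sigma_i)$.
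\begin{enumerate}
\item[(i)] $\rho(\sigma_i)<T(\sigma_i)$, and $\sigma_{i+1}$ is the least element of $S$ greater than $\rho(\sigma_i)$.
\item[(ii)] $\bbH_{T(\sigma_i)}(X_n,A_i)\geq e^{-\eps_i}$ for every $n\leq\rho(\sigma_i)$.
\item[(iii)] $\sum_i\eps_i/\log(i+1)<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to fix $M\geq1$ and work on the event $\mathcal A$ that $S$ is infinite and $\rho(m)<T(m)$ for all $m\geq M$. With the convention $\rho(\infty)=\inf\emptyset=\infty$, define stopping times and events
\[
\sigma_1=\inf\{n\in S:n\geq M\},\qquad
\sigma_{i+1}=\inf\{n\in S:n>\rho(\sigma_i)\},\qquad
F_i=\{\sigma_i<\infty,\ \rho(\sigma_i)\geq T(\sigma_i)\}.
\]
Then $F_i\in\cF_{\sigma_{i+1}}$. On $\mathcal A$ every $\sigma_i$ is finite and no $F_i$ occurs, so (i) holds and Lemma~\ref{lem:mart} applies.

Suppose that $\sigma_i\leq n<\rho(\sigma_i)$. Then $F_i$ occurs if $X$ avoids $A_i$ during $[n,n+T(\sigma_i))$, so the Markov property gives
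\[
1-\bbH_{T(\sigma_i)}(X_n,A_i)\leq\bbP(F_i\mid\cF_n)\leq s_i.
\]
If $n<\sigma_i$ or $n=\rho(\sigma_i)$ then $X_n\in A_i$ and the left side is zero. Discard finitely many initial indices so that $s_i\leq1/2$ for all $i$, and put $\eps_i=-\log(1-s_i)\leq2s_i$. Shifting the index does not affect the convergence in (iii).
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Work on the event that there are infinitely many records and finitely many cut times. Let $t_k$ be the first time at which $Z$ equals $z_k$, and apply Proposition~\ref{prop:ladder} with $S=\{t_1,t_2,\dots\}$ and $T\equiv\infty$. Optional stopping gives $h(x)\geq\bbH_\infty(x,A)\min_Ah$ for every state $x$ and finite set $A$. Hence (ii) implies
\[
Z^*_{\rho(\sigma_i)}\geq e^{-\eps_i}Z^*_{\sigma_i-1}.
\]
By (i), each record time $t_k\geq\sigma_1$ lies in one of the intervals $[\sigma_i,\rho(\sigma_i)]$. In that case $k\geq i$, since $\sigma_1<\dots<\sigma_i$ all belong to $S$. Telescoping within each interval, we obtain
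\[
\sum_{k:\,t_k\geq\sigma_1}\frac{\log(z_{k-1}/z_k)}{\log(k+1)}
\leq\sum_{i\geq1}\frac{\log\bigl(Z^*_{\sigma_i-1}/Z^*_{\rho(\sigma_i)}\bigr)}{\log(i+1)}
\leq\sum_{i\geq1}\frac{\eps_i}{\log(i+1)}<\infty.\qedhere
\]
\end{proof}

\section{Nearly diffusive walks}\label{sec:speed}

In this section we apply Proposition~\ref{prop:ladder} with $S=\N$ and with $T$ finite and nondecreasing. Then $\sigma_{i+1}=\rho(\sigma_i)+1$, so the bound (ii) holds at every state of $A_{i+1}$. Regard the sets $A_i$ as fixed and run a fresh copy of the chain. The strong Markov property gives the following \textbf{descent property}.
\begin{quote}
Let $i\leq j$. With probability at least $\exp(-\eps_i-\dots-\eps_j)$, a copy of the chain started at any given state of $A_{j+1}$ visits $A_j,A_{j-1},\dots,A_i$ in turn, waiting fewer than $T(\sigma_j)$ steps (possibly none) for each visit.
\end{quote}

\subsection{From approximate cut times to cut times}

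\begin{proof}[Proof of Theorem \ref{thm:approx}]
Work on the event that $X$ has finitely many cut times and $X[0,n_k]\cap X[n_{k+1},\infty)=\emptyset$ for all large $k$. We show that this event is null. Put $T(m)=n_{k+1}$, where $k$ is the least index with $m\leq n_k$. Then $\rho(m)<T(m)$ for all large $m$, so Proposition~\ref{prop:ladder} applies. For large $k$, let
\[
i(k)=\max\{i:\sigma_i\leq n_k\}\qquad\text{and}\qquad L_k=\sum_{i=i(k)}^{i(k+1)}\eps_i.
\]
Since $\sigma_{i(k)+1}\leq T(\sigma_{i(k)})\leq n_{k+1}$, the sequence $i(k)$ is strictly increasing. Each $\eps_i$ therefore appears in at most two of the sums $L_k$. As $i(k+1)\leq n_{k+1}$, (iii) gives
\begin{equation}\label{eq:L1}
\sum_k\frac{L_k}{\log n_{k+1}}<\infty.
\end{equation}

Let $E_k\in\cF_{n_{k+3}}$ be the event that $X[n_{k+1},n_{k+2})$ meets $X[0,n_k]$ or that $X[n_{k+2},n_{k+3})$ meets $X[0,n_{k+1}]$. Only finitely many $E_k$ occur. Conditional Borel--Cantelli, applied separately to even and odd $k$, gives $\sum_k\bbP(E_k\mid\cF_{n_{k+1}})<\infty$.

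We compute $\bbP(E_k\mid\cF_{n_{k+1}})$ by continuing the path from $X_{n_{k+1}}\in A_{i(k+1)+1}$ with a fresh copy of the chain. With probability at least $e^{-L_k}$, this copy visits $A_{i(k+1)},\dots,A_{i(k)}$ in turn, with waits shorter than $n_{k+2}$. All these sets lie in $X[0,n_{k+1}]$, and the last lies in $X[0,n_k]$. If the last visit happens before time $n_{k+2}$, the first alternative in $E_k$ holds. Otherwise one of the visits happens during $[n_{k+2},2n_{k+2})$, and the second alternative holds. Therefore
\begin{equation}\label{eq:L2}
\sum_ke^{-L_k}<\infty.
\end{equation}

By \eqref{eq:L1}, the sum of $\log k/\log n_{k+1}$ over those $k$ with $L_k\geq\frac12\log k$ is finite. For the remaining $k$, the bound $n_{k+1}\geq2^k$ gives $\log k/\log n_{k+1}=O(k^{-1/2})=O(e^{-L_k})$, which is summable by \eqref{eq:L2}. This contradicts the hypothesis on $(n_k)$.

For the last assertion we may take $C\in\N$ deterministic. Put $n_k=\lceil\exp((C+2)k\log^2(k+2))\rceil$, which satisfies the hypotheses. We have $\log\log n_k\sim\log k$ and $n_{k+1}/n_k\geq\frac12\exp((C+2)\log^2k)$, so \eqref{eq:approx} implies the required disjointness.
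\end{proof}

\subsection{The proof of Theorem \ref{thm:speed}}

To pass from \eqref{eq:speed} to \eqref{eq:approx} we need an upper bound on the displacement. The absence of cut times supplies one.

\begin{lemma}\label{lem:upper}
Let $X$ be the random walk on a network, started at $o$. Almost surely on the event that $X$ has finitely many cut times and $d(o,X_n)\geq n^{1/3}$ for all large $n$, we have $d(o,X_n)<4\sqrt{n\log n}$ for all large $n$.
\end{lemma}

\begin{proof}
The set $X[0,m)$ lies within distance $m-1$ of $o$. On the given event we therefore have $\rho(m)<m^3$ for large $m$, and may take $T(m)=m^3$. For large $n$, let $j\leq n$ be such that $\sigma_j\leq n<\sigma_{j+1}$. The descent property, (iii) and Kronecker's lemma give
\begin{equation}\label{eq:back}
\bbH_{n^4}(X_n,A_1)\geq\exp(-\eps_1-\dots-\eps_n)=n^{-o(1)}.
\end{equation}

Next we use Carne's formula \cite{Car}, which says that $P^n=\bbE[\mathsf T_{|Y_n|}(P)]$, where $Y$ is simple random walk on $\Z$ and $\mathsf T_k$ is the Chebyshev polynomial of degree $k$. Each $\mathsf T_k(P)$ is a contraction of $\ell^2(c)$. If $f$ is supported at distance at least $r$ from $o$, then $\mathsf T_k(P)f(o)=0$ for $k<r$. Since $\bbP(|Y_n|\geq r)\leq2e^{-r^2/2n}$, we get
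\[
|P^nf(o)|\leq2e^{-r^2/2n}c(o)^{-1/2}\|f\|_{\ell^2(c)}.
\]
Take $r=4\sqrt{n\log n}$ and $f(x)=P^k(x,y)\mathbf 1(d(o,x)\geq r)$, which has norm at most $c(y)^{1/2}$. Summing over $k<n^4$ and over $y$ in a fixed finite set $A$ gives
\[
\bbE\bigl[\bbH_{n^4}(X_n,A)\mathbf 1(d(o,X_n)\geq r)\bigr]\leq C_An^{-4}.
\]
By Markov's inequality and Borel--Cantelli, almost surely only finitely many $n$ satisfy both $d(o,X_n)\geq4\sqrt{n\log n}$ and $\bbH_{n^4}(X_n,A)\geq1/n$. This holds simultaneously for the countably many finite sets $A$, and in particular for $A_1$. Comparing with \eqref{eq:back} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:speed}]
Work on the event that \eqref{eq:speed} holds and there are finitely many cut times. By Lemma~\ref{lem:upper}, $X[0,n]$ lies within distance $4\sqrt{n\log n}$ of $X_0$ for large $n$. The right side of \eqref{eq:speed} is eventually increasing. Hence, for large $n$ and all $m\geq n\exp((2C+2)(\log\log n)^2)$,
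\[
d(X_0,X_m)\geq\sqrt n\exp\bigl((1-o(1))(\log\log n)^2\bigr)>4\sqrt{n\log n}.
\]
Thus \eqref{eq:approx} holds, and Theorem~\ref{thm:approx} shows that the event is null.
\end{proof}

\section{The Diaconis--Freedman conjecture}\label{sec:DF}

Given its crossing numbers, a trajectory is an Eulerian trail of an infinite directed multigraph, a point of view also used in \cite{JLP}. We show that such a graph carries at most one ``uniform'' law on Eulerian trails. The key is that the order in which two edges are used can be read off from the Green's function of the multigraph itself.

Graphs in this section are directed, have finite degrees, and may have loops and parallel edges. Each has an \textbf{entrance edge} $\fs$, which has a head but no tail. A finite graph also has an \textbf{exit edge} $\ft$, which has a tail but no head. An \textbf{Eulerian trail} is a list $\xi_0=\fs,\xi_1,\dots$ containing every edge exactly once, in which each edge starts where the previous one ends. In the finite case it ends with $\ft$. We write $e\preceq f$ if $e$ appears no later than $f$.

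The \textbf{edge walk} moves from an edge $e$ to a uniformly chosen edge leaving the head of $e$, and is killed after $\ft$. We write $Q$ for its transition matrix on a graph $D$, and $g_D=\sum_{k\geq0}Q^k$ for its Green's function.

\subsection{Eulerian trails in finite graphs}

The following identity is in the spirit of the BEST theorem \cite{BEST}. We prove it by a switching argument.

\begin{lemma}\label{lem:finite}
Let $D$ be a finite graph that has an Eulerian trail, and let $\mu$ be the uniform law on its Eulerian trails. For all edges $e$ and $f$,
\[
g_D(\fs,f)=1\qquad\text{and}\qquad g_D(e,f)-g_D(f,e)=\mu(e\preceq f)-\mu(f\preceq e).
\]
\end{lemma}

\begin{proof}
Let $E$ be the edge set. A \emph{wiring} is a bijection $\pi:E\setminus\{\ft\}\to E\setminus\{\fs\}$ such that $\pi(e)$ always starts where $e$ ends. A wiring splits $E$ into a trail from $\fs$ to $\ft$ and some cycles. The wirings without cycles correspond to Eulerian trails; let $W\geq1$ be their number.

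Let $\cW_f$ be the set of wirings in which every cycle contains $f$. Write $e\to f$ if $f$ is among $e,\pi(e),\pi^2(e),\dots$, and define
\[
w(e,f)=\#\{\pi\in\cW_f:e\to f\},\qquad w^+(e,f)=\#\{\pi\in\cW_f:\pi(e)\to f\},
\]
with $w^+(\ft,f)=0$. These counts agree when $e\neq f$. When $e=f$, their difference counts the wirings in $\cW_f$ in which $f$ is not on a cycle, and these are the Eulerian trails. Thus $w=WI+w^+$.

We claim that $w^+(a,f)=w^+(b,f)$ whenever $a$ and $b$ have the same head. Let $\pi\in\cW_f$ satisfy $\pi(a)\to f$ and $\pi(b)\not\to f$. Let $\alpha$ be the part of the orbit of $\pi(a)$ strictly before it first reaches $f$. Let $\beta$ be the orbit of $\pi(b)$, which avoids $f$ and so ends at $\ft$. Neither $\alpha$ nor $\beta$ contains $a$ or $b$. Indeed, $a\in\alpha$ or $b\in\beta$ would give a cycle avoiding $f$, while $b\in\alpha$ or $a\in\beta$ would give $\pi(b)\to f$.

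Let $\pi'$ be obtained by exchanging the values of $\pi$ at $a$ and $b$. Then $\pi'(b)$ leads along $\alpha$ to $f$, and $\pi'(a)$ leads along $\beta$ to $\ft$ without meeting $f$. Every cycle of $\pi'$ is either a cycle of $\pi$ or passes through $b$, so $\pi'\in\cW_f$. The exchange is therefore a bijection between the wirings counted only by $w^+(a,f)$ and those counted only by $w^+(b,f)$. This proves the claim.

As $a$ ranges over the edges entering a vertex, $\pi(a)$ ranges over the edges leaving it. Averaging over $a$ and using the claim gives $w^+=Qw$, so $(I-Q)w=WI$. The edge walk can reach $\ft$ from every edge, so $g_D=(I-Q)^{-1}=w/W$. Separating the wirings with and without a cycle, we obtain
\[
g_D(e,f)=\mu(e\preceq f)+\frac1W\#\{\text{wirings with exactly one cycle, which contains both $e$ and $f$}\}.
\]
The last term is symmetric in $e$ and $f$, and it vanishes when $e=\fs$.
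\end{proof}

\subsection{Uniqueness in infinite graphs and the proof of Theorem \ref{thm:DF}}

Call a law on the Eulerian trails of an infinite graph \textbf{locally uniform} if any two finite trails from $\fs$ that use the same set of edges are equally likely to be an initial segment.

\begin{proposition}\label{prop:unique}
An infinite graph $D$ has at most one locally uniform law on its Eulerian trails.
\end{proposition}

\begin{proof}
Let $\xi$ have a locally uniform law $\mu$. Since $D$ has an Eulerian trail, the edge walk can reach every edge from $\fs$.

\smallskip
\emph{Step 1: a limiting Green's function.} We construct a finite function $g\geq0$ on pairs of edges such that
\begin{equation}\label{eq:g}
g(\fs,f)=1,\qquad g=I+Qg,\qquad g(e,f)-g(f,e)=\mu(e\preceq f)-\mu(f\preceq e).
\end{equation}
Let $D_n$ be the finite graph with edges $\xi_0,\dots,\xi_n$, where $\xi_n$ is made into the exit edge by detaching its head. Given $D_n$, the list $\xi_0,\dots,\xi_n$ is a uniform Eulerian trail of $D_n$. Choose deterministic finite edge sets $K_n$ increasing to the edge set of $D$ so slowly that the events $B_n=\{K_n\subseteq\{\xi_0,\dots,\xi_{n-1}\}\}$ have probability tending to $1$. Note that $B_n$ is determined by $D_n$. For $e,f\in K_n$, put $g_n(e,f)=\bbE[g_{D_n}(e,f)\mid B_n]$.

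For fixed $e$ and large $n$, the edge walks on $D_n$ and $D$ have the same transition probabilities from $e$ on the event $B_n$. By Lemma~\ref{lem:finite}, each individual equation in \eqref{eq:g} therefore holds for $g_n$ when $n$ is large, with $\mu(\cdot\mid B_n)$ in place of $\mu$. Given $e$, choose $k$ with $Q^k(\fs,e)>0$ and put $C_e=1/Q^k(\fs,e)$. Iterating the second equation $k$ times and using the first gives $g_n(e,f)\leq C_e$ for large $n$. A pointwise subsequential limit $g$ then satisfies \eqref{eq:g}, and $g(e,f)\leq C_e$ for all $f$.

\smallskip
\emph{Step 2: $g=g_D$.} We first show that, for each fixed $e$,
\begin{equation}\label{eq:vanish}
g(f,e)\to0\qquad\text{as $f$ leaves every finite set.}
\end{equation}
Let $(f_j)$ be any sequence of distinct edges. After passing to a subsequence, $g(\cdot,f_j)$ converges pointwise to a finite function $u$. The first two equations of \eqref{eq:g} give $u(\fs)=1$ and $u=Qu$. In every trail only finitely many edges precede $e$, so $\mu(f_j\preceq e)\to0$. The third equation now gives
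\[
u(e)=1+\lim_{j\to\infty}g(f_j,e)\geq1\qquad\text{for every }e.
\]
The harmonic function $u$ thus attains its minimum at $\fs$, from which every edge can be reached. Hence $u\equiv1$ and $g(f_j,e)\to0$. This proves \eqref{eq:vanish}.

Iterating the second equation gives $g=\sum_{k<m}Q^k+Q^mg$ for every $m$. In particular $g_D\leq g<\infty$, so the edge walk visits each edge finitely often. By \eqref{eq:vanish} and bounded convergence, $Q^mg\to0$ pointwise. Therefore $g=g_D$.

\smallskip
\emph{Step 3: the law of the next edge.} Let $v$ be the head of $\fs$ and let $\Delta$ be its out-degree. If $\Delta=1$ then $\xi_1$ is forced, so suppose that $\Delta\geq2$. The trail begins with $\Delta-1$ loops at $v$, and permuting these loops preserves $\mu$. An edge $e$ leaving $v$ is therefore the $i$th departure from $v$ with probability $\mu(\xi_1=e)$ for each $i<\Delta$. Summing over the other edges $f$ leaving $v$, we get
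\begin{equation}\label{eq:first}
\binom\Delta2\mu(\xi_1=e)=\sum_{f\neq e}\mu(e\preceq f)=\frac12\sum_{f\neq e}\bigl(1+g_D(e,f)-g_D(f,e)\bigr).
\end{equation}
So the law of $\xi_1$ is determined by $D$. Given $\xi_1=e$, the trail $(\xi_1,\xi_2,\dots)$ is locally uniform on the graph obtained by deleting $\fs$ and making $e$ the entrance edge. By induction, $D$ determines $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DF}]
The crossing numbers determine $X_0$, which is the only state with more departures than arrivals. Let $D(N)$ be the graph with an entrance edge into $X_0$ and with edges $(x,y,j)$ from $x$ to $y$ for $1\leq j\leq N(x,y)$. Its degrees are finite by transience. Given $X$, assign the labels $j$ to the steps from $x$ to $y$ in a uniformly random order, independently for different pairs $(x,y)$. This turns $X$ into an Eulerian trail $\xi$ of $D(N)$.

Let $\gamma$ and $\gamma'$ be two finite labelled trails with the same starting state and the same set of edges. Their underlying paths have the same length, endpoint and crossing numbers. Replacing one path by the other as the initial segment of $X$ is thus a measure-preserving bijection between the two cylinder sets. It preserves $N$ and every event $B\in\mathcal E$. Moreover, the conditional probability of assigning the required labels depends only on $N$ and on the common set of edges. Hence
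\[
\bbP(B\cap\{\xi\text{ begins with }\gamma\})=\bbP(B\cap\{\xi\text{ begins with }\gamma'\})\qquad\text{for every }B\in\mathcal E.
\]
There are countably many pairs $(\gamma,\gamma')$, and $\sigma(N)\subseteq\mathcal E$. It follows that the regular conditional laws of $\xi$ given $\mathcal E$ and given $N$ are almost surely both locally uniform laws on the Eulerian trails of $D(N)$. By Proposition~\ref{prop:unique} they coincide. Thus $\mathbf 1_B=\bbP(B\mid N)$ almost surely for every $B\in\mathcal E$.
\end{proof}

\begin{remark}
We used the Markov property only through the fact that the probability of a finite path depends only on its starting state and its crossing numbers. This is the definition of partial exchangeability in \cite{DF}. Equation \eqref{eq:first}, applied at each step to the graph of unused edges, gives the conditional law of the trail given $N$.
\end{remark}

\subsection{Occupation numbers do not suffice}

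Let $V_n(x)$ be the number of visits to $x$ up to time $n$, and let $V=\lim_nV_n$. The following example has the same mechanism as Kaijser's example for hidden Markov chains \cite{Kai}: the observations reveal the increments of a binary sequence but not its values.

\begin{proposition}\label{prop:Kai}
There is a transient Markov chain for which the exchangeable $\sigma$-algebra $\bigcap_n\sigma(V_n,X_{n+1},X_{n+2},\dots)$ is not generated by $V$ up to null sets.
\end{proposition}

\begin{proof}
The chain passes through levels $k=1,2,\dots$. Level $k$ has a large integer parameter $K=K_k$, two \emph{hubs} $\theta\in\Z/2\Z$, and further states $(\theta,j)$ for $1\leq j\leq K^7$. From hub $\theta$ the chain moves to hub $\theta$ of the next level with probability $K^{-3}$. Otherwise it tosses a fair coin, and either stays put or moves to $(\theta,j)$ for a uniform $j$. From $(\theta,j)$ it moves to $(\theta+1,j)$ with probability $K^{-2}$, and otherwise to hub $\theta$. The initial state is an extra state that leads to a uniform hub of level $1$. Let $\theta_k$ be the hub at which level $k$ is entered.

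Cut the passage through level $k$ at the visits to hubs. Each piece is a hold, a \emph{return} (an excursion back to the same hub), a \emph{switch} to the other hub, or the final exit. The number $J_k$ of switches is geometric with mean of order $K$, and $\theta_{k+1}=\theta_k+J_k$ modulo $2$. Let $\hat J_k$ be the number of $j$ for which both $(0,j)$ and $(1,j)$ are visited; this is a function of $V$. We have $\hat J_k=J_k$ unless two pieces use the same $j$ or some return visits both sides. The number of pieces is geometric with mean $K^3$, so
\[
\bbP(\hat J_k\neq J_k)=O(K^6K^{-7}+K^3K^{-4})=O(1/K).
\]

We claim that changing $\theta_k$ changes the joint law of $J_k$ and the occupation numbers of level $k$ by $o(1)$ in total variation as $K\to\infty$. Condition on $J_k$. The switches divide the passage into $m_0$ sojourns on side $0$ and $m_1$ on side $1$, where $m_0+m_1=J_k+1$ and $|m_0-m_1|\leq1$. Changing $\theta_k$ exchanges $m_0$ and $m_1$. Independently for the two sides, the number $H_\theta$ of visits to hub $\theta$ is a sum of $m_\theta$ independent geometric variables with success probability $p=O(K^{-2})$. Given $H_\theta$, the number $U_\theta$ of returns to that hub is binomial with $H_\theta-m_\theta$ trials and success probability $1/2+o(1)$.

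The likelihood ratio for $H_\theta$ with $m+1$ rather than $m\geq1$ sojourns is $(H_\theta-m)p/(m(1-p))$, which has variance $1/(m(1-p))$. Changing the number $n$ of binomial trials by one costs $O(n^{-1/2})$ in total variation. Both $m_\theta$ and $H_\theta-m_\theta$ tend to infinity in probability, so the law of $(J_k,H_0,H_1,U_0,U_1)$ changes by $o(1)$. Given these five numbers, the law of the occupation numbers does not depend on $\theta_k$, because a switch in either direction visits $(0,j)$ and $(1,j)$ equally often. This proves the claim.

Choose $K_k$ so that both this total variation distance and $\bbP(\hat J_k\neq J_k)$ are at most $2^{-k}$. Then
\[
\Theta=\lim_{k\to\infty}\bigl((\theta_k+\hat J_1+\dots+\hat J_{k-1})\bmod2\bigr)
\]
exists almost surely and is measurable with respect to the exchangeable $\sigma$-algebra. Couple two copies of the chain level by level, starting from opposite hubs. With probability at least $\prod_k(1-2^{-k})>0$, they have the same $V$ and enter every level at opposite hubs. They then have different values of $\Theta$, so $\Theta$ is not almost surely a function of $V$.
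\end{proof}

\section{Sharpness for birth-death chains}\label{sec:sharp}

Let $X$ be a transient chain on $\Z_{\geq0}$ started at $0$, with $P(0,1)=1$ and $P(j,j+1)=1-P(j,j-1)\in[1/2,1)$ for $j\geq1$. Let $h(j)=\bbG(j,0)/\bbG(0,0)$ be the probability of hitting $0$ from $j$, and put $\delta_j=1-h(j+1)/h(j)$. Cs\'aki, F\"oldes and R\'ev\'esz \cite[Theorem 1.1]{CFR} proved that $X$ has finitely many cut times almost surely if $\sum_{j\geq2}\delta_j/\log j<\infty$. They proved the converse under the assumption $1/\delta_j=O(j\log j)$, which they expected to be removable. For cut times, Theorem~\ref{thm:main} removes it.

\begin{corollary}\label{cor:bd}
For such a chain, the following are equivalent: \eqref{eq:main} holds; $X$ has infinitely many cut times almost surely; $\sum_{j\geq2}\delta_j/\log j=\infty$.
\end{corollary}

\begin{proof}
The records are $z_j=h(j)$. The first statement implies the second by Theorem~\ref{thm:main}, and the second implies the third by the result just quoted. The third implies the first because $\log(z_j/z_{j+1})\geq\delta_j$.
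\end{proof}

We finish by showing that the exponent in Theorems~\ref{thm:approx} and~\ref{thm:speed} is optimal. The chain is essentially that of \cite[Theorem 5.1]{CFR}.

\begin{proposition}\label{prop:sharp}
For every $b>2$ there is a nearest-neighbour network on $\Z_{\geq0}$, with all conductances at least $1$, whose random walk from $0$ almost surely has finitely many cut times and satisfies
\[
X_n\geq\sqrt n\,e^{-(\log\log n)^b}\qquad\text{and}\qquad X[0,n]\cap X\bigl[ne^{(\log\log n)^b},\infty\bigr)=\emptyset\qquad\text{for all large }n.
\]
\end{proposition}

\begin{proof}
Fix $1<a<b-1$, and define
\[
h(x)=\exp\Bigl(-\int_{16}^{x+16}\frac{\mathrm dt}{t(\log\log t)^a}\Bigr),\qquad c(j,j+1)=\frac1{h(j)-h(j+1)}.
\]
The function $h$ is convex and decreases from $1$ to $0$. The conductances are therefore increasing and at least $1$, and $h(j)$ is both the resistance from $j$ to infinity and the probability of hitting $0$ from $j$. Since $\delta_j\sim j^{-1}(\log\log j)^{-a}$, there are finitely many cut times almost surely by \cite[Theorem 1.1]{CFR}.

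Let $\tau_r$ be the hitting time of $r$. The expected number of visits to $j$ is $c(j)h(j)\leq2/\delta_j$, so $\bbE\tau_r=O(r^2\log r)$. By Borel--Cantelli, almost surely $\tau_{2^k}\leq4^kk^3$ for all large $k$. Next let $\ell_k=\lfloor2^k\exp(-3(\log k)^{1+a})\rfloor$. The probability of visiting $\ell_k$ after time $\tau_{2^k}$ is $h(2^k)/h(\ell_k)\leq k^{-3+o(1)}$, which is summable.

Thus, if $n$ is large and $\tau_{2^k}\leq n<\tau_{2^{k+1}}$, then $2^k\leq n\leq4^{k+1}(k+1)^3$ and $X_n>\ell_k$. It follows that almost surely
\[
X_n\geq\sqrt n\exp\bigl(-4(\log\log n)^{1+a}\bigr)\qquad\text{for all large }n.
\]
Lemma~\ref{lem:upper} then gives $X_n<4\sqrt{n\log n}$ for all large $n$. Since $1+a<b$, these two bounds imply both assertions.
\end{proof}

\end{document}
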